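\documentclass[a4paper,fleqn,11pt]{amsart}

\usepackage{mathptmx}
\usepackage{cite}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\EU}{\mathrm{EU}}
\newcommand{\EL}{\mathrm{EL}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title[Monodromy on homotopy groups]{Monodromy of hypersurface sections on homotopy groups\,---\,a description via elementary unitary groups}
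\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14D05, 14F35, 32S50, 19G38, 22D55.}
\keywords{Homotopy group; quasi-projective variety; monodromy variation; vanishing cycle; elementary unitary group; property~(T).}

\begin{abstract}
Theorems of Zariski--van Kampen type compare the homotopy groups of a variety $X$ with those of a generic section $Y$ by means of monodromy operators. We determine the group that these operators form. Let $X$ be a non-singular projective variety of dimension $n+1\geq 2$, with arbitrary fundamental group $\pi$, and let $Y$ be cut out by a hypersurface of degree at least $5$. We show that the monodromy group acting on $\pi_n(Y)$ (for $n=1$, on the abelianized kernel of $\pi_1(Y)\to\pi$) is generated by an elementary unitary group over $\Z[\pi]$ and one Picard--Lefschetz operator. It has Kazhdan's property~(T), and it is not linear over $\C$ unless $\pi$ is virtually abelian. For the non-singular part of an arbitrary irreducible quasi-projective variety, the same description applies to the subgroup generated by the nodal degenerations.
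\end{abstract}

\maketitle

\section{Introduction}

Let $X:=\overline X\setminus Z$ be a non-singular connected quasi-projective variety of dimension $n+1\geq 2$ in the complex projective space $\PP^N$ (the closure $\overline X$ may be singular), and let $Y$ be its section by a generic hypersurface of degree $d$. The Lefschetz theorem (cf.~\cite{GM,HL}) says that the pair $(X,Y)$ is $n$-connected. The first place where the homotopy groups of $X$ and $Y$ can differ is therefore the kernel of the natural surjection
\begin{equation}\label{natural}
\pi_n(Y)\to\pi_n(X).
\end{equation}
For the complement of a plane curve, O.~Zariski \cite{Z} and E.~R.~van Kampen \cite{vK} described this kernel in terms of the monodromy of a pencil. Their theorem was extended to higher homotopy groups by A.~Libgober \cite{Li} and by D.~Ch\'eniot and C.~Eyral \cite{CE}. For fundamental groups of singular varieties, see C.~Eyral and P.~Petrov \cite{EP}. In all these results the monodromy operators are part of the data. The purpose of this paper is to find out which operators occur.

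For homology with integer coefficients the answer is classical. It rests on the work of W.~Ebeling \cite{Eb1}, W.~Janssen \cite{Ja} and S.~Chmutov \cite{Ch} on vanishing lattices, which A.~Beauville \cite{Be} applied to hypersurfaces and complete intersections. If the sections can acquire a sufficiently complicated singularity, then the monodromy group has finite index in the isometry group of the vanishing lattice. With coefficients in a sheaf of finite rank, the Zariski closure of the monodromy group was studied by N.~Katz \cite{Ka}. For curves on a \emph{simply connected} surface, I.~Banerjee and N.~Salter \cite{BS} determined the monodromy group inside the mapping class group; see \cite{Ba} for related work in which the surface need not be simply connected.

The kernel of (\ref{natural}) is a different kind of object. It is a module over the ring $\Lambda:=\Z[\pi]$, where $\pi:=\pi_1(X)$, and it carries a hermitian or skew-hermitian form with values in $\Lambda$. In general this ring is neither commutative nor noetherian, and its finite-dimensional representations need not separate its elements. Thus one can use neither the Euclidean algorithm, on which the theory of vanishing lattices depends, nor algebraic groups.

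We prove that the monodromy group nevertheless has a uniform description as soon as $d\geq 5$, with no assumption on $\pi$, on $n$ or on the embedding. Suppose for simplicity that $X$ is projective and $n$ is even, and let $\V$ be the kernel of (\ref{natural}). There are classes $e,f\in\V$, with $\la e,e\ra=\la f,f\ra=0$ and $\la e,f\ra=1$, such that the monodromy group on $\pi_n(Y)$ is generated by the reflection exchanging $e$ and $f$ and by \emph{all} the operators
\begin{equation*}
x\mapsto x+\la x,u\ra v-\la x,v\ra u-\la x,u\ra c\,u,
\end{equation*}
where $u\in\{e,f\}$, the class $v\in\V$ is orthogonal to $e$ and $f$, and $c\in\Lambda$ satisfies $c+\bar c=\la v,v\ra$. These operators generate the elementary unitary group of hermitian $K$-theory. The general statement is Theorem \ref{mt}. It is proved for a universal group of variation operators, and so it covers homology with coefficients in every local system on $X$ at once.

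We deduce that this universal group has Kazhdan's property (T) (Theorem \ref{thm-T}). For projective $X$ it follows that the monodromy groups of all the finite local systems on $X$ form a single family of expanders. We also find that the monodromy group on homotopy contains the group $\EL_3(\Z[\pi])$ of elementary matrices. To our knowledge, no determination of this monodromy group for arbitrary $\pi$ has appeared in the literature.

Two limits of the result should be stated. For $n=1$, we describe the action on the abelianization of the kernel of (\ref{natural}), not on the kernel itself. For $Z\neq\emptyset$, we describe the normal subgroup generated by the degenerations with a node in $X$; the full monodromy group also contains operators coming from tangencies with $Z$.

Several ideas are borrowed. The use of one complicated singularity goes back to \cite{Be}. Writing an Eichler operator as a quotient of two Picard--Lefschetz operators is standard for vanishing lattices, and E.~Looijenga \cite{Lo} used Eichler operators over the group ring of a finite group to study coverings of surfaces. The algebraic language is that of \cite{Wa,HO,Pe}. The new point is Proposition \ref{prop-gen}. It says that the monodromy group is generated by the stabilizer of one hyperbolic plane and by an element of order three which permutes three such planes. This takes the place of the Euclidean algorithm over $\Lambda$.

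\begin{notation}
We put $\eps:=(-1)^n$. We write $a\mapsto\bar a$ for the anti-involution of $\Lambda$ with $\bar g=g^{-1}$ for $g\in\pi$, and we set
\begin{equation*}
\Lambda_0:=\{b-\eps\bar b\mid b\in\Lambda\}.
\end{equation*}
The universal covering of $X$ is $\widetilde X$, and the preimage in $\widetilde X$ of a subset $S\subseteq X$ is $\widetilde S$. Modules are left modules, except that local systems on $X$ are regarded as right $\Lambda$-modules. For classical Picard--Lefschetz theory we refer to \cite{AGV,Eb2}.
\end{notation}

\section{Picard--Lefschetz and Eichler variation operators}\label{sect-op}

Fix a Whitney stratification $\Xi$ of $\overline X$ whose open stratum is $X$, and an integer $d\geq 2$. Let $P$ be the projective space of forms of degree $d$ on $\PP^N$. Let $B\subseteq P$ be the Zariski open set of the forms \emph{transverse to} $\Xi$, that is, whose restriction to each stratum is transverse to zero. By the first isotopy theorem of Thom--Mather, the sections $Y_s:=X\cap\{s=0\}$ form a locally trivial fibration over $B$, and so do the spaces $\widetilde Y_s$. Choose a base point $b\in B$ and put $Y:=Y_b$. As $B$ is connected, we may change $b$ whenever convenient.

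\subsection{Monodromy and vanishing classes}
The space $\widetilde Y$ is connected, and it is simply connected if $n\geq 2$. Set
\begin{equation*}
H:=\pi_n(\widetilde Y)=\pi_n(Y)\ \text{ if } n\geq 2,
\qquad H:=H_1(\widetilde Y)\ \text{ if } n=1.
\end{equation*}
In the second case, $H$ is the abelianized kernel of (\ref{natural}). In both cases $H$ is a $\Lambda$-module. The intersection numbers in $\widetilde Y$ define a form
\begin{equation*}
\la x,y\ra:=\sigma\sum_{g\in\pi}(x\cdot gy)\,g\in\Lambda,
\qquad \sigma:=-(-1)^{n(n-1)/2},
\end{equation*}
which satisfies $\la ax,a'y\ra=a\la x,y\ra\overline{a'}$ and $\la y,x\ra=\eps\overline{\la x,y\ra}$. The group $\pi_1(B,b)$ acts on $H$ by $\Lambda$-linear isometries.

Let $C$ be the set of pairs $(s,y)\in P\times X$ such that $s|_X$ vanishes to order at least $2$ at $y$. It is a projective bundle over $X$, of dimension $\dim P-1$. Let $C^\circ\subseteq C$ be the Zariski open subset where the critical point $y$ is non-degenerate and $s$ is transverse to $\Xi$ away from $y$. It is non-empty by Bertini's theorem, because the forms singular at $y$ have no other base point. We call $s$ \emph{nodal} if $(s,y)\in C^\circ$ for some $y$.

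A nodal form and a lift of its node to $\widetilde X$ determine a vanishing sphere in $\widetilde Y_{s'}$, for $s'\in B$ near $s$. Orienting this sphere and transporting it along a path of $B$ gives an element of $H$, which we call a \emph{vanishing class}.

\begin{definition}
We denote by $\Delta$ the set of vanishing classes, by $\V\subseteq H$ the subgroup generated by $\Delta$, and by $G$ the image of $\pi_1(B,b)$ in $\operatorname{Aut}(\V)$.
\end{definition}

The set $\Delta$ is stable under $\pm\pi$, so $\V$ is a $\Lambda$-submodule. For $\delta\in\Delta$ we have $\la\delta,\delta\ra=-(1+\eps)$.

\begin{lemma}\label{lem-orbit}
For any $\delta\in\Delta$, we have $\Delta=G\delta\cup G(-\delta)$.
\end{lemma}

\begin{proof}
The set $G\delta\cup G(-\delta)$ depends only on the point of $C^\circ\times_X\widetilde X$ from which $\delta$ arises, and it is a locally constant function of this point. Now $C^\circ\times_X\widetilde X$ is connected, being the complement of a proper analytic subset in a projective bundle over $\widetilde X$.
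\end{proof}

The monodromy along the simple loop associated with $\delta$ acts on $H$ by
\begin{equation}\label{PL}
x\mapsto x+\la x,\delta\ra\,\delta .
\end{equation}
For $n=1$ this is the Picard--Lefschetz formula, applied to all the lifts of the vanishing circle. For $n\geq 2$, the monodromy is supported in disjoint tubular neighbourhoods of the lifts of the vanishing sphere. Represent $x$ by a sphere which meets these tubes in finitely many fibre discs. Each disc and its image under the monodromy form a sphere in the corresponding tube, and the variation of $x$ is the sum of these spheres. Since a tube is homotopy equivalent to $S^n$, their classes are given by the homological formula, and (\ref{PL}) follows.

If $X$ is projective, the nodal forms are dense in the hypersurface $P\setminus B$. The simple loops then generate $\pi_1(B,b)$.

\subsection{The ring of variation operators}
Let $\E$ be the abelian group generated by symbols $[v|w]$, for $v,w\in\V$, which are additive in each variable and satisfy $[av|w]=[v|\bar aw]$ for $a\in\Lambda$. The product
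\begin{equation*}
[v|w]\,[v'|w']:=[\,v'\,|\,\la w',v\ra w\,]
\end{equation*}
makes $\E$ an associative ring, to which we adjoin a unit. This ring acts on $H$ by $[v|w]\,x:=\la x,v\ra w$. For any local system $V$ on $X$, it acts on $H_n(Y;V)$ by $[v|w]\,x:=\la x,v\ra\otimes w$, where $\la x,v\ra\in V$ is the intersection number, multiplied by $\sigma$.

The formula $[v|w]^*:=\eps[w|v]$ defines an anti-involution, and $\alpha[v|w]\beta^*=[\beta v|\alpha w]$. In particular, if $\gamma\in1+\E$ is \emph{unitary}, that is, if $\gamma^*=\gamma^{-1}$, then
\begin{equation}\label{conj}
\gamma\,[v|w]\,\gamma^{-1}=[\gamma v|\gamma w].
\end{equation}

\begin{definition}
For $\delta\in\Delta$, the \emph{Picard--Lefschetz operator} is the unitary element $T_\delta:=1+[\delta|\delta]$. We denote by $\Gamma\subseteq 1+\E$ the group generated by these operators.
\end{definition}

On $H$ and on every $H_n(Y;V)$, the operator $T_\delta$ acts as the monodromy along a simple loop associated with $\delta$. Hence the image of $\Gamma$ in the automorphism group of any of these groups, or of any direct sum of them, is the group generated by the monodromies around nodal forms. \emph{If $X$ is projective, it is the whole monodromy group.}

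An element $\varphi\in G$ acts on $\E$ by the ring automorphism $[v|w]\mapsto[\varphi v|\varphi w]$. This automorphism permutes the $T_\delta$, and so it preserves $\Gamma$. By (\ref{conj}), the image in $G$ of an element of $\Gamma$ acts on $\E$ by conjugation.

\subsection{Self-intersections and Eichler operators}
Let $S\subseteq\Delta$ be a set which generates the module $\V$. Pull the form $\la\,,\ra$ back to the free $\Lambda$-module with basis $S$. On this free module there is a unique map $\hat q$ with values in $\Lambda/\Lambda_0$ which equals $-1$ on the basis and satisfies
\begin{equation*}
\hat q(x+y)=\hat q(x)+\hat q(y)+\la x,y\ra,\qquad \hat q(ax)=a\,\hat q(x)\,\bar a.
\end{equation*}
It is given by
\begin{equation}\label{qformula}
\hat q\Bigl(\sum_i a_i\delta_i\Bigr)=-\sum_i a_i\bar a_i+\sum_{i<j}a_i\la\delta_i,\delta_j\ra\bar a_j .
\end{equation}
For $v\in\V$, let $q_S(v)\subseteq\Lambda$ be the union of the classes $\hat q(x)$, where $x$ runs through the preimages of $v$. The preimages of $0$ are orthogonal to everything. Therefore $q_S(0)$ is an additive group containing $\Lambda_0$, each $q_S(v)$ is a coset of it, and
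\begin{equation*}
q_S(v+w)=q_S(v)+q_S(w)+\la v,w\ra,\qquad a\,q_S(v)\,\bar a\subseteq q_S(av).
\end{equation*}
Every $c\in q_S(v)$ satisfies $c+\eps\bar c=\la v,v\ra$. We put $q:=q_\Delta$. This function is $G$-invariant. Since $\Delta$ is stable under $\pm\pi$, the set $q(v)$ is the union of the cosets
\begin{equation}\label{qsum}
-r+\sum_{i<j}\la\delta_i,\delta_j\ra+\Lambda_0,
\quad\text{where } v=\delta_1+\dots+\delta_r \text{ and } \delta_i\in\Delta .
\end{equation}

Let $u,v\in\V$ and $c\in\Lambda$ be such that $0\in q(u)$, $\la u,v\ra=0$ and $c\in q(v)$. The associated \emph{Eichler operator} is
\begin{equation*}
E(u,v,c):=1+[u|v]-\eps[v|u]-\eps[u|cu].
\end{equation*}
It is unitary, it preserves $q$, and it acts by
\begin{equation*}
x\mapsto x+\la x,u\ra v-\eps\la x,v\ra u-\eps\la x,u\ra c\,u.
\end{equation*}
Expanding the products in $\E$ gives the identities
\begin{align}
E(u,v,c)\,E(u,v',c')&=E(u,\,v+v',\,c+c'+\la v',v\ra),\label{prod}\\
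E(u,aw,0)&=E(w,-\eps\bar a u,0) &&\text{if } 0\in q(w),\ w\perp u,\label{sym}\\
T_{\delta+u}\,T_\delta^{-1}&=E(u,\delta,-\eps) &&\text{if } \delta,\,\delta+u\in\Delta,\ \delta\perp u.\label{key}
\end{align}

\begin{definition}
A \emph{hyperbolic pair} is a pair $(e,f)$ of elements of $\V$ with $\la e,f\ra=1$, $0\in q(e)$ and $0\in q(f)$. The \emph{elementary unitary group} $\EU(e,f)\subseteq 1+\E$ is generated by all the operators $E(e,v,c)$ and $E(f,v,c)$, where $v\in\V$ is orthogonal to $e$ and $f$, and $c\in q(v)$.
\end{definition}

\begin{remark}\label{rk-EL}
Suppose that $(e_i,f_i)$, $1\leq i\leq 3$, are mutually orthogonal hyperbolic pairs. They span a free module $\Lambda^6$, and $\V=\Lambda^6\oplus W$, where $W$ is the orthogonal complement. The symbols $[v|w]$ with $v,w\in\Lambda^6$ span a subring of $\E$ which kills $W$ and maps isomorphically onto $\operatorname{End}_\Lambda(\Lambda^6)$. The operators $E(e_i,af_j,0)$, for $i\neq j$ and $a\in\Lambda$, act by elementary matrices on the span of the $e_i$, and by the dual matrices on the span of the $f_i$. So they generate a copy of $\EL_3(\Lambda)$, which acts faithfully on $\V$. Those with $i=1$ or $j=1$ already generate it. By (\ref{sym}), it is contained in $\EU(e_1,f_1)$.
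\end{remark}

\section{Statements of the main results}\label{sect-smr}

We first recall the classical theorem in the only case that we need. Let $L$ be the Milnor lattice of an ordinary point of multiplicity $5$ in $n+1\geq 2$ variables, with its intersection form multiplied by $\sigma$. Let $\Delta_L\subseteq L$ be the set of vanishing cycles; it generates $L$. The pair $(L,\Delta_L)$ is isomorphic to that of $z_0^5+\dots+z_n^5$. There is a unique function $q_L\colon L\to\Z/(1-\eps)\Z$ which equals $-1$ on $\Delta_L$ and satisfies $q_L(v+w)=q_L(v)+q_L(w)+\la v,w\ra$.

\begin{theorem}[{cf.~\cite{Eb1} for $n$ even, \cite{Ja,Ch} for $n$ odd, and \cite[\S 7]{Eb2}}]\label{thm-EJ}
An element $v\in L$ belongs to $\Delta_L$ if and only if $q_L(v)=-1$ and $\la v,L\ra=\Z$.
\end{theorem}

Our main result is the following.

\begin{theorem}\label{mt}
Assume that $d\geq 5$. Then $\V$ contains three mutually orthogonal hyperbolic pairs, the first of which, $(e,f)$, has the following properties.
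\begin{enumerate}
\item The set $\Delta$ of vanishing classes is the orbit of $e-f$ under $\EU(e,f)$. It contains every $v\in\V$ orthogonal to $e$ and $f$ such that $-1\in q(v)$ and $\la v,\V\ra=\Lambda$.
\item The group $\Gamma$ is generated by $\EU(e,f)$ and $T_{e-f}$. The subgroup $\EU(e,f)$ is normal, and its index divides $2$ if $n$ is even and $4$ if $n$ is odd.
\end{enumerate}
In particular, if $X$ is projective, then the monodromy group on $H$, and on $H_n(Y;V)$ for any local system $V$ on $X$, is the image of the group generated by $\EU(e,f)$ and $T_{e-f}$.
\end{theorem}

\begin{remark}
The function $q$ adds little to the hermitian form. If $n$ is even, then $\Lambda_0=\{c\mid c+\bar c=0\}$, so that $q(v)=\{c\mid c+\bar c=\la v,v\ra\}$. This gives the statement in the introduction. If $n$ is odd, the equation $c-\bar c=\la v,v\ra$ determines $c$ modulo $\Lambda_0$ except for the parities of its coefficients at the elements $g$ with $g^2=1$. Thus $q$ plays the role of the classical quadratic form modulo~$2$.
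\end{remark}

The module $\V$ is identified by the next statement, which is of Zariski--van Kampen type and is proved by a standard pencil argument. Its hypothesis always holds if $X$ is projective, and it holds for any $X$ when $d$ is large.

\begin{proposition}\label{prop-ker}
Assume that some form of degree $d$ vanishes on $Z$ but not identically on $X$. Then $\V$ is a finitely generated $\Lambda$-module. It is the kernel of $\pi_n(Y)\to\pi_n(X)$ if $n\geq 2$, and it is equal to $H$ if $n=1$.
\end{proposition}

\begin{theorem}\label{thm-T}
Assume that $d\geq 5$ and that the $\Lambda$-module $\V$ is finitely generated. Then $\Gamma$ has Kazhdan's property \emph{(T)}.
\end{theorem}

\begin{corollary}\label{cor}
Assume that $X$ is projective and $d\geq 5$.
\begin{enumerate}
\item The monodromy group on $H$ has property \emph{(T)} and contains $\EL_3(\Z[\pi])$. If it has a faithful finite-dimensional complex representation, then $\pi$ is virtually abelian.
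\item Fix a finite generating set of $\pi_1(B,b)$, and let $V$ run through all the local systems of finite abelian groups on $X$. The Cayley graphs of the monodromy groups on $H_n(Y;V)$ have a spectral gap bounded below by a positive constant independent of $V$.
\end{enumerate}
\end{corollary}

\begin{proof}
The monodromy groups on $H$ and on $\bigoplus_V H_n(Y;V)$ are quotients of $\Gamma$, so they have property (T). The finite quotients of a group with property (T) have a uniform spectral gap, which gives (2). The subgroup $\EL_3(\Lambda)$ is provided by Theorem \ref{mt} and Remark \ref{rk-EL}. If it is linear over $\C$, then by \cite{KS} an ideal of finite index of $\Lambda$ embeds in a complex matrix algebra. In that case $\C[\pi]$ satisfies a polynomial identity, and $\pi$ is virtually abelian by \cite{IP}.
\end{proof}

\begin{remark}
The classical conclusion, finite index in the isometry group, is false over $\Lambda$. Suppose that $X$ is projective and that $g\in\pi$ has infinite order in $H_1(X)$. Extend scalars to the fraction field of $\Z[H_1(X)/\text{torsion}]$. Then each $T_\delta$ has determinant $\pm1$. On the other hand, the isometry which multiplies $e$ and $f$ by $g$ and fixes their orthogonal complement has determinant $g^2$.
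\end{remark}

The remaining sections contain the proofs of Theorem \ref{mt}, Proposition \ref{prop-ker} and Theorem \ref{thm-T}.

\section{Proof of Theorem \ref{mt}}\label{proof-mt}

Throughout this section, $d\geq 5$. In \S\ref{ss-local} we collect the facts about the lattice $L$ that we need. In \S\ref{ss-pencil} we use a special pencil to obtain generators of $G$. In \S\ref{ss-global} we show that $\Gamma$ contains all the generators of $\EU(e,f)$.

\subsection{The local lattice}\label{ss-local}
The algebraic constructions of Section \ref{sect-op} also apply to $(\Z,L,\Delta_L,q_L)$ in place of $(\Lambda,\V,\Delta,q)$, where $q_L(v)$ is viewed as a subset of $\Z$. We write $\E_L$ and $\Gamma_L$ for the resulting ring and group. The first lemma holds in both settings.

\begin{lemma}\label{lem-A}
Let $(e,f)$ be a hyperbolic pair, and let $v$ be orthogonal to $e$ and $f$. Assume that $\la v,w\ra=1$ for some $w$, and let $c\in q(v)$. Then an element of $\EU(e,f)$ sends $v$ to $e+\bar cf$.
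\end{lemma}

\begin{proof}
After projection, we may assume that $w$ is orthogonal to $e$ and $f$. Any operator $E(e,-\eps w,c')$ sends $v$ to $v+e$. The operator $E(f,-v,c)$ sends $v+e$ to $e+\eps(\la v,v\ra-c)f=e+\bar cf$.
\end{proof}

The second lemma is Eichler's classical reduction, and it holds only over $\Z$.

\begin{lemma}\label{lem-B}
Let $(e,f)$ and $(e',f')$ be orthogonal hyperbolic pairs of $L$. Every $v\in L$ is sent by some element of $\EU(e,f)$ to a vector orthogonal to $e$ and $f$.
\end{lemma}

\begin{proof}
Let $a,b,a',b'$ be the coordinates along $e,f,e',f'$. We use the four operators
\begin{align*}
E(e,f',0)&\colon\ a\mapsto a-\eps a',\quad b'\mapsto b'+\eps b;\\
E(f,e',0)&\colon\ a'\mapsto a'+a,\quad b\mapsto b-b';\\
E(f,f',0)&\colon\ b\mapsto b-\eps a',\quad b'\mapsto b'+a;\\
E(e,e',0)&\colon\ a'\mapsto a'+\eps b,\quad a\mapsto a-b'.
\end{align*}
The first two act by generators of $\SL_2(\Z)$ on $(a,a')$ and on $(b,b')$. The last two do so on $(b,a')$. Hence any coordinate can be moved, up to sign, to the position $a'$. If the four coordinates of $v$ are not all zero, take a vector in its orbit with a non-zero coordinate of the least possible absolute value, and move that coordinate to the position $a'$. Powers of the first and third operators reduce $a$ and $b$ modulo $a'$. By minimality, both remainders are zero.
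\end{proof}

Put $F:=z_0^4+\dots+z_n^4$, and let $L_F$ be its Milnor lattice, with the form again multiplied by $\sigma$.

\begin{lemma}\label{lem-pairs}
For any homomorphism $L_F\to L$ preserving the forms, there are three mutually orthogonal hyperbolic pairs in $L$, the first of which lies in the image of $L_F$.
\end{lemma}

\begin{proof}
Recall that lowering the exponents of a Brieskorn singularity gives a sublattice of its Milnor lattice, and that adding two squares changes only the sign of the intersection form (cf.~\cite{AGV}).

Let $n$ be odd. The plane curves with exponents $(4,5)$ and $(3,4)$ give a unimodular sublattice of rank $12$ in $L$, and one of rank $6$ in the image of $L_F$. A unimodular skew-symmetric lattice of rank $2k$, with any quadratic function modulo $2$, contains $k-1$ orthogonal hyperbolic pairs, by Arf's normal form.

Let $n$ be even. The exponents $(3,4,5)$ give an even unimodular sublattice of $L$ of rank $24$ and signature $\pm16$ (cf.~\cite{Br}), which contains four orthogonal hyperbolic pairs. The lattice with exponents $(4,4,4)$ maps onto the primitive lattice of a quartic K3 surface by a map preserving the forms, and so it contains a hyperbolic pair.

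In both cases we have three orthogonal hyperbolic pairs $(e_i,f_i)$ in $L$, and a hyperbolic pair $(e,f)$ in the image of $L_F$. By Lemmas \ref{lem-B} and \ref{lem-A}, after moving the three pairs by an isometry of $(L,q_L)$, we may assume that $e_1=e$. For $u\in\{e_2,f_2,e_3,f_3\}$, replace $u$ by $u-\la u,f\ra e$. This gives two orthogonal hyperbolic pairs which are orthogonal to $e$ and $f$.
\end{proof}

\begin{lemma}\label{lem-local}
Let $(e_i,f_i)$, $1\leq i\leq 3$, be mutually orthogonal hyperbolic pairs of $L$. Then $\Gamma_L$ is generated by $T_{e_1-f_1}$ and the subgroup $\EU(e_1,f_1)$ of $1+\E_L$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm-EJ}, $e_1-f_1\in\Delta_L$. By the same theorem and Lemmas \ref{lem-B} and \ref{lem-A}, every $\delta\in\Delta_L$ is sent to $e_1-f_1$ by an element of $\EU(e_1,f_1)$. In view of (\ref{conj}), $\Gamma_L$ is contained in the group described.

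Conversely, let $u\in\{e_1,f_1\}$, and let $L'$ be the orthogonal complement of the first pair. By (\ref{prod}), the pairs $(v,c)$ with $v\in L'$, $c\in q_L(v)$ and $E(u,v,c)\in\Gamma_L$ form a group. If $\delta\in\Delta_L\cap L'$, then $\delta+u\in\Delta_L$ by Theorem \ref{thm-EJ}, so this group contains $(\delta,-\eps)$ by (\ref{key}).

These vectors $\delta$ generate $L'$. Indeed, if $v$ is orthogonal to the first two pairs and $c\in q_L(v)$, then
\begin{equation*}
\delta(v,c):=e_2+v-(1+c)f_2
\end{equation*}
lies in $\Delta_L\cap L'$. We have $f_2=\delta(e_3,0)+\delta(f_3,0)-\delta(e_3+f_3,1)-\delta(0,0)$, and from this we obtain $e_2$ and then every $v$.

So each $v\in L'$ occurs in our group with some $c$. The commutator of two elements lying over $e_2$ and $f_2$ is $(0,\pm(1-\eps))$. Hence every $c\in q_L(v)$ occurs.
\end{proof}

\subsection{A pencil through a point of multiplicity five}\label{ss-pencil}
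Fix $x\in X$ and an affine chart of $\PP^N$ centred at $x$. Identify forms of degree $d$ with polynomials of degree at most $d$ in this chart. Choose linear functions $z_0,\dots,z_n$ which are local coordinates on $X$ at $x$. Let $s_1$ be a generic polynomial vanishing to order $5$ at $x$. Then $s_1|_X$ has an ordinary point of multiplicity $5$ at $x$, and by Bertini's theorem $s_1$ is transverse to $\Xi$ away from $x$.

Let $K\subseteq X$ be a closed Milnor ball for $s_1$ at $x$, and fix a lift of $K$ to $\widetilde X$. Let $\mathcal N\subseteq P$ be a sufficiently small open ball around $s_1$. Over $\mathcal N$, the family of sections is trivial outside the interior of $K$. For $b\in\mathcal N\cap B$, the space $Y_b\cap K$ is a Milnor fibre of $s_1$. It is $(n-1)$-connected, so we get a homomorphism
\begin{equation*}
\iota\colon L=H_n(Y_b\cap K)\to H.
\end{equation*}
It preserves the forms, because the lifts of $K$ are disjoint.

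The group $\pi_1(\mathcal N\cap B,b)$ is generated by simple loops around nodal forms, and their vanishing classes are the images of vanishing cycles of the singularity. Conversely, $\mathcal N$ contains morsifications of $s_1$, obtained by adding affine functions of $z$. Therefore $\iota(\Delta_L)\subseteq\Delta$. It follows that $\iota(L)\subseteq\V$ and $q_L(v)\subseteq q(\iota v)$, and that $\iota$ induces a ring homomorphism $\E_L\to\E$ sending $\Gamma_L$ into $\Gamma$. Moreover, $\Gamma_L$ and $\pi_1(\mathcal N\cap B,b)$ have the same image in $G$.

\begin{lemma}\label{lem-pencil}
There are a point $b\in\mathcal N\cap B$ and a homomorphism $L_F\to L$ preserving the forms such that $G$ is generated by the image of $\Gamma_L$ and by elements which fix the image of $L_F$ in $\V$ pointwise.
\end{lemma}

\begin{proof}
Choose $r>0$ such that $s_1+t(F-\eta)\in\mathcal N$ whenever $|t|\leq r$ and $0\leq\eta\leq1$. Choose $R$ so large that $\{F=1\}\cap\{|w|\leq R\}$ is a Milnor fibre of $F$, transverse to the sphere $|w|=R$. In the space of bounded holomorphic functions on the ball $|w|<R+1$, the function $F-1$ has a convex open neighbourhood $\mathcal O$ over which the zero sets in $\{|w|\leq R\}$ form a trivial fibration.

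Put $s_0:=F-\rho^4$, with $\rho>0$. Since $s_1$ vanishes to order $5$, we have
\begin{equation*}
\rho^{-4}(s_0+t's_1)(\rho w)=F(w)-1+O(\rho),
\end{equation*}
uniformly for $|w|\leq R+1$ and $|t'|\leq 1/r$. Fix $\rho<1$ so small that the ball $|z|\leq\rho(R+1)$ lies in $K$ and that all these functions lie in $\mathcal O$. The line $\ell$ spanned by $s_0$ and $s_1$ is then the union of two closed discs with the following properties:
\begin{enumerate}
\item the disc $D_1:=\{s_1+ts_0\mid |t|\leq r\}$ is contained in $\mathcal N$;
\item for each member $s$ of the disc $D_0:=\{s_0+t's_1\mid |t'|\leq 1/r\}$, the function $\rho^{-4}s(\rho w)$ belongs to $\mathcal O$.
\end{enumerate}
By compactness, both properties persist when $s_0$, $s_1$ and $r$ are perturbed slightly, with $K$, $\mathcal N$, $\mathcal O$ and $\rho$ kept fixed. So we may assume that $\ell$ is generic, and that the circle $D_0\cap D_1$ lies in $B$. Take $b$ on this circle. By Zariski's theorem, $\pi_1(\ell\cap B,b)\to\pi_1(B,b)$ is onto. By the Seifert--van Kampen theorem, $G$ is therefore generated by the monodromies along loops in $D_1\cap B$ and loops in $D_0\cap B$.

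By (1), loops of the first kind act through $\Gamma_L$. By (2), the spaces $Y_s\cap\{|z|\leq\rho R\}$ are Milnor fibres of $F$, and they form a trivial fibration over the \emph{whole} disc $D_0$. The inclusion of the fibre over $b$ in $Y_b\cap K$ gives the homomorphism $L_F\to L$. Loops of the second kind fix its image in $\V$ pointwise.
\end{proof}

Apply Lemma \ref{lem-pairs} to this homomorphism. We obtain three orthogonal hyperbolic pairs $(e_i,f_i)$ in $L$, and we use the same letters for their images in $\V$. Put $(e,f):=(e_1,f_1)$. Let $M\subseteq\V$ be the orthogonal complement of the first pair, and let $W\subseteq\V$ be that of all three pairs. Set
\begin{equation*}
G_1:=\{\varphi\in G\mid \varphi e=e,\ \varphi f=f\}.
\end{equation*}
The cyclic permutation matrix belongs to $\SL_3(\Z)=\EL_3(\Z)$. By Remark \ref{rk-EL} and Lemma \ref{lem-local}, it defines an element $\tau\in\Gamma\cap\EU(e,f)$ such that
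\begin{equation*}
\tau e_i=e_{i+1},\qquad \tau f_i=f_{i+1}\quad(i\in\Z/3),\qquad \tau|_W=\mathrm{id}.
\end{equation*}
We also write $\tau$ for its image in $G$.

\begin{proposition}\label{prop-gen}
The group $G$ is generated by $G_1$ and $\tau$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem-pencil}, $G$ is generated by $G_1$ and the image of $\Gamma_L$. By Lemma \ref{lem-local} and (\ref{prod}), $\Gamma_L$ is generated by $T_{e-f}$ and by the operators $E(u,v,c)$ with $u\in\{e,f\}$, where $v$ is either orthogonal to the three pairs or one of $e_2,f_2,e_3,f_3$. Each of these generators fixes one of the three pairs. Hence its image in $G$ is conjugate to an element of $G_1$ by a power of $\tau$.
\end{proof}

\subsection{From the local lattice to the module $\V$}\label{ss-global}

\begin{proposition}\label{prop-all}
For every $v\in M$ and every $c\in q(v)$, the operator $E(e,v,c)$ belongs to $\Gamma$.
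\end{proposition}

For $v\in M$, put
\begin{equation*}
q_0(v):=\{c\in q(v)\mid E(e,v,c)\in\Gamma\}.
\end{equation*}
We must show that $q_0=q$ on $M$. Since $G$ preserves $\Gamma$ and $q$, the function $q_0$ is $G_1$-invariant.

If $u$ is one of the six basis vectors, write $u^*$ for the other vector of its pair. For $u\in\{e_2,f_2\}$ and $w\in\{e_3,f_3\}$, the operator $E(u,w,0)$ is conjugate by $\tau$ to one of the generators in Lemma \ref{lem-local}. So it belongs to $\Gamma$, and it acts on $\V$ as an element of $G_1$. Write it as $1+N_{u,w}$. The $\Lambda$-linear map $N_{u,w}$ satisfies
\begin{equation}\label{Nuw}
N_{u,w}(u^*)=\pm w,\qquad N_{u,w}(w^*)=\pm u,
\end{equation}
and it kills $W$ and the other four basis vectors.

\begin{claim}\label{claim-1}
The set $q_0(v)$ is non-empty for every $v\in M$.
\end{claim}

\begin{proof}
Let $M_0$ be the set of $v\in M$ with $q_0(v)\neq\emptyset$. It is an additive subgroup by (\ref{prod}), and it contains $e_2$ by Lemma \ref{lem-local}. Being $G_1$-invariant, it is stable under the ring generated by the maps $N_{u,w}$.

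This ring contains all the matrix units on $e_2,f_2,e_3,f_3$, extended by zero on $W$. Indeed, by (\ref{Nuw}), $N_{u,w}N_{u,w^*}$ is, up to sign, the matrix unit $u^*\mapsto u$. Similarly $N_{u,w}N_{u^*,w}$ is the matrix unit $w^*\mapsto w$. Products of these give the four diagonal units, and multiplying those by the $N_{u,w}$ gives the remaining ones. Consequently
\begin{equation*}
M_0=Ie_2\oplus If_2\oplus Ie_3\oplus If_3\oplus W_0
\end{equation*}
for additive subgroups $I\subseteq\Lambda$ and $W_0\subseteq W$, with $1\in I$.

Now consider the additive group $\V_0:=Ie_1\oplus If_1\oplus M_0$. It is invariant under $G_1$, whose elements are $\Lambda$-linear and fix $e_1$ and $f_1$. By the above formula, it is also invariant under $\tau$. So it is $G$-invariant, by Proposition \ref{prop-gen}. It contains $\pm(e-f)$, and hence the whole of $\Delta$, by Lemma \ref{lem-orbit}. As $\Delta$ generates $\V$ additively, we get $\V_0=\V$ and $M_0=M$.
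\end{proof}

\begin{claim}\label{claim-2}
We have $q_0(v)=q(v)$ for every $v\in M$.
\end{claim}

\begin{proof}
By (\ref{prod}) and Claim \ref{claim-1}, $\Theta:=q_0(0)$ is an additive group, and each $q_0(v)$ is a coset of $\Theta$. The commutator of two operators lying over $ae_2$ and $f_2$ is $E(e,0,\pm(a-\eps\bar a))$. Thus $\Lambda_0\subseteq\Theta$. We may therefore view $q_0$ as a function $M\to\Lambda/\Theta$, and it satisfies
\begin{equation}\label{q0}
q_0(v+v')=q_0(v)+q_0(v')+\la v,v'\ra .
\end{equation}
The element $1+N_{u,w}$ of $G_1$ sends $au^*$ to $au^*\pm aw$, and $aw^*$ to $aw^*\pm au$. By invariance and (\ref{q0}), we obtain $q_0(aw)=q_0(au)=0$ for all $a\in\Lambda$.

Extend $q_0$ to $\V$ by $q_0(a_1e_1+b_1f_1+v):=a_1\bar b_1+q_0(v)$, for $v\in M$. The extension satisfies (\ref{q0}) and is $G_1$-invariant. It is also $\tau$-invariant, because
\begin{equation*}
q_0\Bigl(\sum_{i=1}^3(a_ie_i+b_if_i)+v\Bigr)=\sum_{i=1}^3a_i\bar b_i+q_0(v)
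\quad\text{for } v\in W.
\end{equation*}
So it is $G$-invariant. It takes the value $-1$ on $\pm(e-f)$, and hence on all of $\Delta$. Comparing (\ref{q0}) with (\ref{qsum}), we see that every $c\in q(v)$ lies in the coset $q_0(v)$.
\end{proof}

This completes the proof of Proposition \ref{prop-all}.

\subsection{Conclusion}
Write $T:=T_{e-f}$ and $\EU:=\EU(e,f)$. The operator $T$ sends $e$ to $f$ and fixes $M$ pointwise. Hence $E(f,v,c)=T\,E(e,v,c)\,T^{-1}$, and Proposition \ref{prop-all} shows that $\EU\subseteq\Gamma$.

The subgroup $\EU$ is invariant under $G_1$, which permutes its generators. It is invariant under $\tau$, which it contains. By Proposition \ref{prop-gen}, it is $G$-invariant, and in particular it is normal in $\Gamma$.

For the same two reasons, the orbit $\EU\cdot(e-f)\subseteq\Delta$ is $G$-invariant. It contains $f-e$, since $\operatorname{diag}(-1,-1,1)\in\SL_3(\Z)$. By Lemma \ref{lem-orbit}, it is equal to $\Delta$. Together with Lemma \ref{lem-A}, this proves (1).

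It follows that every $T_\delta$ is conjugate to $T$ by an element of $\EU$. So $\Gamma$ is generated by $\EU$ and $T$. If $n$ is even, then $T^2=1$. If $n$ is odd, then $T^4=1+4[e-f|e-f]$ is a matrix of $\SL_2(\Z)$, in the basis $e,f$, congruent to the identity modulo $4$. Such matrices lie in the group generated by $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$, that is, by $E(e,0,2)$ and $E(f,0,2)$. Hence $T^4\in\EU$. This proves (2), and completes the proof of Theorem \ref{mt}.

\section{Proof of Proposition \ref{prop-ker}}

Let $s_\infty$ be a form as in the statement, and put $X':=\overline X\setminus\{s_\infty=0\}\subseteq X$. Refine $\Xi$ to a Whitney stratification $\Xi'$ with open stratum $X'$. We may assume that $Y=Y_s$ with $s$ generic, and in particular transverse to $\Xi'$. Put $Y':=Y\cap X'$.

The hypersurface $\{s=ts_\infty\}$ of $\overline X\times\C$ is transverse to the product stratification. Its strata are the graph of the function $s/s_\infty$ on $X'$ and the products $(S\cap\{s=0\})\times\C$, where $S\neq X'$ is a stratum of $\Xi'$. Its projection to $\C$ is proper, and it is a submersion on the strata of the second kind. So the only stratified critical points are those of $s/s_\infty$ on $X'$.

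The image of $C\setminus C^\circ$ has codimension at least $2$ in $P$, so a generic line through $s_\infty$ avoids it away from $s_\infty$. Hence the finitely many critical values correspond to nodal forms. By the usual Lefschetz argument, $X'$ is obtained from $Y'$, up to homotopy, by attaching finitely many $(n+1)$-cells along vanishing spheres. Their lifts generate $H_{n+1}(\widetilde{X'},\widetilde{Y'})$.

Next, the natural map
\begin{equation*}
H_{n+1}(\widetilde{X'},\widetilde{Y'})\to H_{n+1}(\widetilde X,\widetilde Y)
\end{equation*}
is onto. To see this, add to $X'$ the strata $S\subseteq X\setminus X'$ of $\Xi'$, one at a time, in order of decreasing dimension. Let $k\geq1$ be the codimension of $S$. Since $Y$ is transverse to $S$, the Thom isomorphism shows that the cokernel at this step embeds in $H_{n+1-2k}(\widetilde S,\widetilde S\cap\widetilde Y)$. This group is zero, because $(S,S\cap Y)$ is $(n-k)$-connected by the Lefschetz theorem, and $n+1-2k\leq n-k$.

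If $n\geq2$, the Hurewicz theorem identifies $H_{n+1}(\widetilde X,\widetilde Y)$ with $\pi_{n+1}(X,Y)$, whose image in $H$ is the kernel of (\ref{natural}). If $n=1$, the boundary map $H_2(\widetilde X,\widetilde Y)\to H$ is onto. In both cases the image contains $\Delta$, and it is generated over $\Lambda$ by finitely many elements of $\Delta$. The proposition follows.

\section{Proof of Theorem \ref{thm-T}}

By Theorem \ref{mt}, it suffices to prove that $\EU$ has property (T). We use two known results. By M.~Ershov and A.~Jaikin-Zapirain \cite{EJ}, the group $\EL_3(A)$ has property (T) for every finitely generated ring $A$; this applies to $A=\Lambda$. By the same authors and M.~Kassabov \cite[Theorem 1.2]{EJK}, if a group is strongly graded by an irreducible classical root system of rank at least $2$, then the union of its root subgroups is a Kazhdan subset. Following the scheme of \cite[\S 2.3]{EJK}, we construct such a grading, and then show that the root subgroups have relative property (T).

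\subsection{A grading of type $BC_2$}
Identify $e_1,f_1,e_2,f_2$ with the four short roots of $BC_2$, in such a way that $u^*$ is the root opposite to $u$. Let $W'\subseteq\V$ be the orthogonal complement of these four vectors. For $u$ and $w$ in different pairs, define
\begin{align*}
X_u&:=\{E(u,v,c)\mid v\in W',\ c\in q(v)\},\\
X_{2u}&:=\{E(u,0,c)\mid c\in q(0)\},\\
X_{u+w}&:=\{E(u,aw,0)\mid a\in\Lambda\}.
\end{align*}
By (\ref{sym}), $X_{u+w}=X_{w+u}$. These groups lie in $\EU$, since $\tau\in\EU$, and they generate it by (\ref{prod}).

They form a grading if, whenever $\beta$ is not a negative multiple of $\alpha$, the commutators of $X_\alpha$ and $X_\beta$ lie in the group generated by the $X_{i\alpha+j\beta}$ with $i,j\geq1$. There are three cases.

First, both groups may consist of operators $E(u,\cdot,\cdot)$ with the same $u$. By (\ref{prod}), they commute unless $\alpha+\beta=2u$, and then the commutators lie in $X_{2u}$.

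Second, we may have $\alpha\in\{u,2u\}$ and $\beta\in\{w,2w\}$. Let $\gamma:=E(w,v,c)\in X_w$. By (\ref{conj}) and (\ref{prod}),
\begin{equation}\label{comm1}
\gamma\,E(u,v',c')\,\gamma^{-1}=E(u,v',c')\,E(u,-\eps\la v',v\ra w,0).
\end{equation}

Third, we may have $\alpha=u+w^*$ and $\beta\in\{w,2w\}$. With $\kappa:=\la w^*,w\ra=\pm1$, the same two identities give
\begin{equation}\label{comm2}
\gamma\,E(u,aw^*,0)\,\gamma^{-1}
=E(u,aw^*,0)\,E(u,-\eps\kappa acw,0)\,E(u,\kappa av,ac\bar a).
\end{equation}
The required inclusions follow from these formulas.

The grading is strong if, for each system of positive roots and each root $\alpha$ not on one of its two boundary rays, $X_\alpha$ lies in the group generated by the positive root subgroups $X_\beta$ with $\beta$ not proportional to $\alpha$ (cf.~\cite[\S 4]{EJK}). A system of positive roots has the form
\begin{equation*}
\{u+w^*,\ u,\ 2u,\ u+w,\ w,\ 2w\},
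\end{equation*}
and the roots to consider are $u$, $2u$ and $u+w$. For the first two, use (\ref{comm2}) with $a=\kappa$. For the third, use (\ref{comm1}) with $v'=ae_3$ and $v=f_3$. Therefore the union of the root subgroups is a Kazhdan subset of $\EU$.

\subsection{Finite generation}

\begin{lemma}\label{lem-fg}
There are $v_1,\dots,v_m\in W'$ and $c_j\in q(v_j)$ such that every element of $X_u$ can be written as
\begin{equation*}
E(u,0,c_0)\prod_{j=1}^mE(u,a_jv_j,a_jc_j\bar a_j),
\quad\text{with } c_0\in\Lambda_0 \text{ and } a_j\in\Lambda .
\end{equation*}
\end{lemma}

\begin{proof}
We first find a finite set $S\subseteq\Delta$ with $q=q_S$. Let $S_0\subseteq\Delta$ be a finite set generating the module $\V$. The group $G$ is finitely generated, being a quotient of $\pi_1(B,b)$. Let $S$ be the union of $S_0$ and its images under a finite set of generators. If $\varphi$ is one of these generators, then $q_S(v)$ and $q_S(\varphi v)$ both contain the set $q_{S_0}(v)=q_{\varphi S_0}(\varphi v)$. They are cosets of the same group, so they are equal. Thus $q_S$ is $G$-invariant. By Lemma \ref{lem-orbit}, $-1\in q_S(\delta)$ for all $\delta\in\Delta$, and then $q=q_S$ by (\ref{qsum}).

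Write the elements of $S$ as $\delta_j=h_j+v_j$, with $v_j\in W'$ and $h_j$ in the span of $e_1,f_1,e_2,f_2$. On this span, consider the function
\begin{equation*}
p(a_1e_1+b_1f_1+a_2e_2+b_2f_2):=a_1\bar b_1+a_2\bar b_2.
\end{equation*}
Modulo $\Lambda_0$ it obeys the same two rules as $\hat q$, and $p(h)\in q(h)$. Hence $c_j:=-1-p(h_j)$ belongs to $q(v_j)$.

Let $v\in W'$ and $c\in q(v)$. We can write $v=\sum a_j\delta_j$ in such a way that $c$ is given by (\ref{qformula}) modulo $\Lambda_0$. Then $\sum a_jh_j=0$ and $v=\sum a_jv_j$. Subtracting $p(\sum a_jh_j)=0$ from (\ref{qformula}), we get
\begin{equation*}
c\equiv\sum_j a_jc_j\bar a_j+\sum_{i<j}\la a_iv_i,a_jv_j\ra \pmod{\Lambda_0}.
\end{equation*}
The lemma now follows from (\ref{prod}).
\end{proof}

\subsection{Conclusion}
Recall that a subset $A\subseteq\EU$ has relative property (T) if, for every $\theta>0$, there are a finite set $Q\subseteq\EU$ and $\theta'>0$ with the following property: in any unitary representation, a unit vector moved by at most $\theta'$ by the elements of $Q$ is moved by at most $\theta$ by the elements of $A$. This holds for finite sets and for subgroups with property (T). It passes to subsets, to finite unions and to finite products.

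By Remark \ref{rk-EL}, each $X_{u+w}$ lies in a copy of $\EL_3(\Lambda)$ inside $\EU$, namely the one attached to the hyperbolic pairs $(u,\pm u^*)$, $(w^*,\pm w)$ and $(e_3,f_3)$. So the union $A$ of the four groups $X_{u+w}$ has relative property (T).

By (\ref{prod}), each $E(u,0,c_0)$ with $c_0\in\Lambda_0$ is a commutator of two elements of $A$. By (\ref{comm2}), each $E(u,av_j,ac_j\bar a)$ is a product of three elements of $A$ and the two fixed elements $E(w,v_j,c_j)^{\pm1}$. By Lemma \ref{lem-fg}, the groups $X_u$, and hence the groups $X_{2u}$, have relative property (T).

Thus the union of the root subgroups is a Kazhdan subset with relative property (T). Hence $\EU$ has property (T), and Theorem \ref{thm-T} is proved.

\end{document}
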